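\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,url}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Cx}{\mathbf{C}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\Q}{\mathscr{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\tor}{\mathfrak{t}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\e}{\varepsilon}
\newcommand{\st}{\ : \ }
\newcommand{\tmin}{\odot}
\newcommand{\tmax}{\circledast}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\PSD}{\mathrm{PSD}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
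\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{claim}[proposition]{Claim}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title{Dynamical entangleability of cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which pairs of finite-dimensional proper cones can be entangled by a continuous reversible evolution: each cone must have a block decomposition whose off-diagonal part is a nonzero complex vector space. This follows from a description of all continuous reversible interactions in any general probabilistic theory whose composite systems lie between the minimal and the maximal tensor product. Up to classically controlled local terms, every such interaction is generated by a Hamiltonian in a tensor product of finite-dimensional $C^*$-algebras. We assume no symmetry of the cones and no transitivity on pure states. As an application, the Bell correlations that can be produced from product states by local operations and continuous reversible interactions are quantum, even in theories which contain Popescu--Rohrlich boxes.
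\end{abstract}

\maketitle

\section{Introduction}

Two proper cones $\C_1$, $\C_2$ have a smallest and a largest natural tensor product, denoted by $\C_1 \tmin \C_2$ and $\C_1 \tmax \C_2$. Aubrun, Lami, Palazuelos and Pl\'avala~\cite{ALPP21} proved Barker's conjecture that these differ unless one of the cones is classical, i.e.\ isomorphic to $\R_+^d$. Cones describe the systems of general probabilistic theories (GPTs), and in that language the theorem says that any two non-classical systems are entangleable. The existence of entanglement is therefore not specific to quantum mechanics~\cite{ALPP22}.

That result concerns the states which are mathematically possible. In a laboratory, entanglement has to be produced. Two systems are prepared independently and left to interact, and the pair evolves reversibly and continuously in time. In this paper we ask which cones can be entangled in this way, and by which interactions. It has long been suspected that the reversible creation of entanglement is a peculiarity of quantum theory; see~\cite{OQP}.

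We answer both questions for arbitrary cones. A pair of cones can be entangled by a continuous reversible evolution, in some GPT, if and only if both cones have a \emph{complex Peirce decomposition}. This is the structure which a positive complex matrix acquires when it is cut into $2 \times 2$ blocks. Moreover, in every GPT each system carries a finite-dimensional $C^*$-algebra, these algebras compose by the tensor product, and every continuous reversible interaction obeys a Schr\"odinger equation
\[ \dot\omega = -i(H\omega - \omega H) + \textnormal{classically controlled local terms}. \]
Neither complex numbers nor an associative product appear in the hypotheses.

Earlier results in this direction fix the shape of the local cones. Gross, M\"uller, Colbeck and Dahlsten~\cite{GMCD10} showed that the reversible dynamics of boxworld is trivial. De la Torre, Masanes, Short and M\"uller~\cite{TMSM12} classified the continuous interactions between qubits. Masanes, M\"uller, P\'erez-Garc\'ia and Augusiak~\cite{MMPA14} showed that among Euclidean balls only the three-dimensional one can interact, and Krumm and M\"uller~\cite{KM19} treated circuits of many balls. The last three papers assume that the local dynamics is transitive on pure states. Reconstructions of quantum theory~\cite{Hardy01,MM11,CDP11} start from general cones, but their postulates include or imply transitivity on the pure states of every system. The same holds for Nakahira's recent derivation of quantum theory from purification and local tomography~\cite{Nakahira26}.

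We make no assumption of this kind, and a single interaction is enough for our conclusions. In this generality the systems themselves need not be quantum: for instance, Euclidean balls of every odd dimension $d \geq 3$ can be entangled. What is always quantum is the interaction.

This gives an answer to the question of Popescu and Rohrlich~\cite{PR94} of what singles out quantum correlations among non-signalling ones. Quantum correlations are exactly those which can be manufactured, in some GPT, by local operations and continuous reversible interactions (Corollary~\ref{cor:bell}). A theory may contain stronger correlations, but it cannot create them in this way.

We work with finite-dimensional cones and keep the two standing assumptions of~\cite{ALPP21,ALPP22}, local tomography and the no-restriction hypothesis. We also use that any two systems of a theory can be composed, as is usual for GPTs~\cite{Barrett07}. The setting of~\cite{MMPA14} involves a single composite system, so the theorem proved there is not formally a special case of ours.

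\section{Notation and statement of the main results}

\subsection{Cones and theories}

Vector spaces are finite-dimensional. A convex cone $\C$ in a real vector space $V$ is \emph{proper} if it is closed, spans $V$ and contains no line. Its dual cone is denoted by $\C^*$. For proper cones $\C_1$, $\C_2$, the cone $\C_1 \tmin \C_2$ is generated by the tensors $x_1 \otimes x_2$ with $x_i \in \C_i$, and $\C_1 \tmax \C_2 = (\C_1^* \tmin \C_2^*)^*$.

We write $V^\Cx$ for the complexification of $V$, and $1$ for any identity operator. An operator $m$ on $V^\Cx$ has a complex conjugate $\overline{m}$. It is \emph{real} if $m = \overline{m}$, in which case we regard it as an operator on $V$. The operators $\re m = (m+\overline m)/2$ and $\im m = (m - \overline m)/2i$ are real. Linear forms are extended complex-linearly, and $um$ stands for $u \circ m$.

\begin{definition}
A \emph{theory} is a set of \emph{systems} with an associative product $(A,B) \mapsto AB$ and a neutral element. Each system $A$ comes with a proper cone $\C_A \subset V_A$ and a \emph{unit} $u_A$ in the interior of $\C_A^*$. We require that
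\begin{equation} \label{eq:theory}
V_{AB} = V_A \otimes V_B, \qquad u_{AB} = u_A \otimes u_B, \qquad \C_A \tmin \C_B \subset \C_{AB} \subset \C_A \tmax \C_B
\end{equation}
for all $A$, $B$, and that permuting the tensor factors maps $\C_{A_1 \cdots A_n}$ onto the cone of the permuted product.
\end{definition}

The \emph{states} of $A$ are the $x \in \C_A$ with $u_A(x)=1$. A \emph{measurement} is a finite family in $\C_A^*$ with sum $u_A$. Classical probability and quantum mechanics are theories. So is any family of cones composed by $\tmin$, or by $\tmax$.

An operator $T$ on $V_A$ is \emph{completely positive} if $(T \otimes 1)(\C_{AR}) \subset \C_{AR}$ for every system $R$. These operators form a closed convex cone $\CP_A$, which is stable under composition and contains no line. Tensor products of completely positive maps are completely positive. We set
\[ K_A = \{ U \st U, U^{-1} \in \CP_A, \ u_A U = u_A \}. \]
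This is a compact group, and it contains every reversible transformation that the theory could consistently allow. We denote its identity component by $K_A^0$ and its Lie algebra by $\kk_A$. A \emph{continuous reversible evolution} is a continuous path in $K_A$ starting at $1$.

The classical information carried by $A$ is described by
\[ \Z_A = \{ a \in \End(V_A) \st 1 + \e a \in \CP_A \textnormal{ and } 1 - \e a \in \CP_A \textnormal{ for some } \e > 0 \}. \]
By Lemma~\ref{lemma:sectors} below, this is a commutative algebra which commutes with $K_A^0$. It is spanned by its minimal idempotents, which are completely positive and which we call \emph{sectors}. If $\C_A$ is not a direct sum of smaller cones, then $\Z_A = \R 1$. A transformation of $A_1 \cdots A_n$ is \emph{controlled} if it has the form
\begin{equation} \label{eq:controlled}
\sum_{z} U_{z,1} z_1 \otimes \cdots \otimes U_{z,n} z_n, \qquad U_{z,l} \in K_{A_l}^0,
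\end{equation}
where $z=(z_1,\dots,z_n)$ runs over all tuples of sectors. Controlled transformations form a group, and they map product states to mixtures of product states.

\subsection{Dynamical entangleability}

We say that a pair $(\C_1,\C_2)$ of proper cones is \emph{dynamically entangleable} if some theory has systems $A$, $B$ with $\C_A \simeq \C_1$ and $\C_B \simeq \C_2$, and a continuous reversible evolution of $AB$ which moves a product state out of $\C_A \tmin \C_B$.

\begin{definition}
A \emph{complex Peirce decomposition} of a proper cone $\C \subset V$ is a decomposition $V = V_0 \oplus V_{1/2} \oplus V_1$ with $V_{1/2} \neq \{0\}$, together with a complex structure on $V_{1/2}$, such that $\C$ is stable under the maps
\begin{equation} \label{eq:peirce}
(x_0, z, x_1) \mapsto (x_0, \lambda z, |\lambda|^2 x_1), \qquad \lambda \in \Cx .
\end{equation}
\end{definition}

The model is the cone $\PSD_n$ of positive semi-definite complex matrices, for $n \geq 2$. There $V_0$ and $V_1$ are two diagonal blocks, and~\eqref{eq:peirce} is a congruence by a block-diagonal matrix with blocks $1$ and $\lambda$.

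\begin{theorem} \label{theorem:main}
A pair of proper cones is dynamically entangleable if and only if both cones have a complex Peirce decomposition.
\end{theorem}

We deduce this from a description of all interactions.

\begin{theorem} \label{theorem:hamiltonian}
In any theory, one can attach to each system $A$ a unital subalgebra $\Q_A \subset \End(V_A^\Cx)$, with an involution making it a $C^*$-algebra, so that the following hold.
\begin{enumerate}
\item[(a)] For $m$, $n \in \Q_A$ we have $m \overline{n} = \overline{n} m$, $\ m\overline{m} \in \CP_A$ and $u_A m = u_A \overline{m^*}$.
\item[(b)] Conjugation by $K_A$ preserves $\Q_A$ and its involution. The real elements of $\Q_A$ are the elements of $\Z_A$.
\item[(c)] $\Q_{AB} = \Q_A \otimes \Q_B$ as $C^*$-algebras.
\item[(d)] Let $S = A_1 \cdots A_n$. Every $X \in \kk_S$ can be written as
\[ X = -i(H - \overline{H}) + X_0, \qquad H = H^* \in \Q_{A_1} \otimes \cdots \otimes \Q_{A_n}, \]
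with $X_0 \in \sum_l \Z_{A_1} \otimes \cdots \otimes \kk_{A_l} \otimes \cdots \otimes \Z_{A_n}$. Every $U \in K_S^0$ can be written as $U = w \overline{w}\, U_0$, with $w \in \Q_S$ unitary and $U_0$ controlled.
\end{enumerate}
\end{theorem}

In quantum mechanics, $m$ acts on matrices by $\omega \mapsto m\omega$, and $\overline m$ by $\omega \mapsto \omega m^*$. With this notation, (a) says that $V_A^\Cx$ is a bimodule on which $\omega \mapsto m \omega m^*$ is completely positive and $u_A$ is a trace. Part (d) is then the Schr\"odinger equation from the introduction.

\subsection{Consequences of Theorems~\ref{theorem:main} and~\ref{theorem:hamiltonian}}

\subsubsection{Bell correlations}

Consider $n$ parties holding systems $A_1,\dots,A_n$, and let $S = A_1\cdots A_n$. Take the smallest convex cone which contains the product states and is stable under $K_S^0$ and under all maps $T_1 \otimes \cdots \otimes T_n$ with $T_l \in \CP_{A_l}$. We call the states in this cone \emph{attainable}. Thus the parties may alternate continuous reversible interactions with arbitrary local operations, using classical communication and post-selection.

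\begin{corollary} \label{cor:bell}
Let $\omega$ be an attainable state. There are finite-dimensional Hilbert spaces $H_l$, a density operator $\rho$ on $H_1 \otimes \cdots \otimes H_n$, and linear maps $\Lambda_l$ sending density operators on $H_l$ to states of $A_l$, such that
\[ \omega = (\Lambda_1 \otimes \cdots \otimes \Lambda_n)(\rho). \]
Consequently, a correlation arises from local measurements on an attainable state of some theory if and only if it is a finite-dimensional quantum correlation.
\end{corollary}

\subsubsection{Circuits}

The next statement applies to arbitrary cones; compare with~\cite{KM19} for balls.

\begin{corollary} \label{cor:circuit}
Consider a circuit on systems $A_1,\dots,A_n$ whose gates are continuous reversible evolutions, applied to a product state and followed by local measurements. Its output distribution is a mixture of output distributions of quantum circuits with the same layout, in which the $l$-th wire has dimension at most $\dim \Q_{A_l}$.
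\end{corollary}

\subsubsection{Some familiar cones}

\begin{corollary} \label{cor:examples}
A polyhedral cone, or a cone of positive semi-definite real matrices, belongs to no dynamically entangleable pair. The cone over the $d$-dimensional Euclidean ball belongs to such a pair if and only if $d$ is odd and $d \geq 3$.
\end{corollary}

This does not conflict with~\cite{MMPA14}, where the composite must be invariant under a transitive group of rotations of each ball.

\begin{remark}
Continuity, reversibility and local tomography are all needed. Compose cones over squares by $\tmax$, and let $A$ and $B$ consist of two squares each. Exchanging one square of $A$ with one square of $B$ is reversible, and it turns a product of two Popescu--Rohrlich boxes into boxes shared between $A$ and $B$. The continuous but irreversible evolution $x \mapsto e^{-t}x + (1-e^{-t})u(x)\omega$ approaches any given state $\omega$. Real quantum mechanics has entangling evolutions, but it violates the first identity in~\eqref{eq:theory}. We do not know whether Theorem~\ref{theorem:main} remains true if only the one composite $AB$ is assumed to exist.
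\end{remark}

\subsection{Sketch of proof and organisation of the paper}

Let $X$ generate an evolution of $AB$. Condition on an event concerning $B$ which is impossible at time $0$. Its probability vanishes to second order in time, and the second-order term is a completely positive map on $A$, quadratic in $X$. Suppose that $X$ is a sum of two elementary tensors whose factors on $A$ commute. Then this map is a sum of two commuting squares, so it factors over the complex numbers as $h\overline h$. Adding local terms to $X$ replaces $h$ by $h-c$, for any $c \in \Cx$. Since complex polynomials split, $f(h)\overline{f(h)}$ is completely positive for every polynomial $f$. This is where the algebras come from.

An argument with two copies shows that all operators $h$ obtained in this way use the same imaginary unit, up to sign. To reach interactions of the special form above, we average $X$ over local tori. The average can be kept nontrivial because there is no action without reaction: if $A$ is driven by a non-classical observable of $B$, then $B$ is driven by a non-classical observable of $A$.

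Several ideas have precedents. Expanding probabilities to first and second order at their zeros is the method of~\cite{TMSM12,MMPA14}. Lemma~\ref{lemma:null}(a) is a form of a theorem of Schneider and Vidyasagar~\cite{SV70}, and two-sided tangent vectors to the cone of transformations are also central in~\cite{Nakahira26}. Associative algebras were obtained from composability in~\cite{GP76,Kapustin13}, under the assumption that observables generate the dynamics. Our two-copy argument is an infinitesimal relative of the fact that tensor-stable positive maps on qubits are completely positive or completely copositive~\cite{MRW16}. A relation between reversibility and back-reaction in GPTs appears in~\cite{GGS23}.

Section~\ref{section:main} derives Theorem~\ref{theorem:main} from Theorem~\ref{theorem:hamiltonian}. Section~\ref{section:lemmas} constructs the algebras, and Section~\ref{section:hamiltonian} proves Theorem~\ref{theorem:hamiltonian}. The corollaries are proved in Section~\ref{section:corollaries}.

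\section{Proof of Theorem~\ref{theorem:main}} \label{section:main}

Suppose first that $K_{AB}^0$ does not preserve $\C_A \tmin \C_B$. By Theorem~\ref{theorem:hamiltonian}, the space $\kk_{AB}$ is spanned by generators of controlled transformations and by the operators $\im (h \otimes h')$, with $h \in \Q_A$ and $h' \in \Q_B$ self-adjoint. If $h$ is real, then $\im(h \otimes h') = h \otimes \im h' \in \Z_A \otimes \kk_B$ generates controlled transformations. Hence some $h$ is not real, and one of its spectral projections $p \in \Q_A$ is not real.

The commuting idempotents $p$ and $\overline p$ give real idempotents $(1-p)(1-\overline p)$, $(p - \overline p)^2$ and $p \overline p$ with sum $1$. Let $V_0$, $V_{1/2}$, $V_1$ be their ranges. Then $V_{1/2} \neq \{0\}$, and $i(p - \overline p)$ is a complex structure on it. For $m = 1-p+\lambda p$, the completely positive map $m \overline m$ is the map~\eqref{eq:peirce}. So $\C_A$ has a complex Peirce decomposition, and so does $\C_B$ by symmetry.

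Conversely, let $\C \subset V$ have a complex Peirce decomposition. Let $V_\pm \subset V_{1/2}^\Cx$ be the eigenspaces of the complex structure for $\pm i$, and let $p$ be the projection onto $V_+ \oplus V_1^\Cx$ along $V_0^\Cx \oplus V_-$. It commutes with $\overline p$. For $m = \alpha(1-p) + \lambda p$ we have
\[ m \overline m (x_0,z,x_1) = (|\alpha|^2 x_0, \lambda \overline\alpha z, |\lambda|^2 x_1), \]
so $m \overline m$ preserves $\C$ for every $m \in \Cx[p]$. Averaging over $|\lambda|=1$ in~\eqref{eq:peirce}, we find a unit $u$ which vanishes on $V_{1/2}$, so that $up = u\overline p$. We also note that
\begin{equation} \label{eq:coherent}
(x_0,z,x_1) \in \C \textnormal{ and } z \neq 0 \quad \Longrightarrow \quad x_0 \neq 0 \textnormal{ and } x_1 \neq 0.
\end{equation}
Indeed, otherwise we could divide~\eqref{eq:peirce} by $|\lambda|$ and let $|\lambda|$ tend to $0$ or to $\infty$, obtaining $\pm z \in \C$.

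Choose such data $(p_1,u_1)$ and $(p_2,u_2)$ for $\C_1$ and $\C_2$. We build a theory whose systems are the words $S = i_1 \cdots i_n$ in the letters $1$ and $2$. Let $\C_S$ be the closed convex cone generated by the vectors
\[ m \overline m (x_1 \otimes \cdots \otimes x_n), \qquad m \in \mathscr{N}_S := \Cx[p_{i_1}] \otimes \cdots \otimes \Cx[p_{i_n}], \quad x_l \in \C_{i_l}. \]
For words of one letter we recover $\C_1$ and $\C_2$. Invariance under permutations and the inclusion $\C_S \tmin \C_{S'} \subset \C_{SS'}$ are clear. Let $m = \sum_k m_k \otimes m'_k \in \mathscr{N}_S \otimes \mathscr{N}_{S'}$, let $x$, $x'$ be product states, and let $f \in \C_S^*$, $f' \in \C_{S'}^*$. Then
\[ (f \otimes f')\big(m \overline m (x \otimes x')\big) = \sum_{j,k} f(m_j \overline{m_k} x) \, f'(m'_j \overline{m'_k} x') \geq 0, \]
because the two matrices in the sum are positive semi-definite. Hence $\C_{SS'} \subset \C_S \tmax \C_{S'}$. By induction the cones are proper and the product units are strictly positive. We have a theory, in which $m \overline m$ is completely positive for every $m \in \mathscr{N}_S$.

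The maps $U_t = \exp\big(it(p_1 \otimes p_2 - \overline{p_1} \otimes \overline{p_2})\big)$ form a continuous reversible evolution of the system $12$. Choose states $x \in \C_1$ and $y \in \C_2$ on extreme rays, with nonzero middle components. By~\eqref{eq:coherent}, the vectors $x$, $p_1x$, $\overline{p_1}x$ are linearly independent, and likewise for $y$. Modulo $x$ in the first factor and $y$ in the second, $U_t(x \otimes y)$ equals
\[ it (p_1x \otimes p_2y - \overline{p_1}x \otimes \overline{p_2}y) + O(t^2). \]
It therefore has rank at least $2$ for small $t \neq 0$. The vector $x \otimes y$ spans an extreme ray of $\C_1 \tmax \C_2$~\cite{NP69}, hence of $\C_{12}$, and so does $U_t(x \otimes y)$. An extreme ray of $\C_{12}$ which lies in $\C_1 \tmin \C_2$ consists of product vectors. Thus $U_t(x \otimes y) \notin \C_1 \tmin \C_2$ for small $t \neq 0$. \qed

\section{Preparatory lemmata} \label{section:lemmas}

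We fix a theory, and we permute tensor factors freely.

\subsection{Null functionals}

The dual cone $\CP_A^*$ spans $\End(V_A)^*$, because $\CP_A$ is closed and contains no line. For $T \in \End(V_A) \otimes \End(V_B)$ and a linear form $\psi$ on $\End(V_B)$, we call $T_\psi = (\Id \otimes \psi)(T)$ a \emph{slice} of $T$.

\begin{lemma} \label{lemma:slice}
If $T \in \CP_{AB}$ and $\psi \in \CP_B^*$, then $T_\psi \in \CP_A$. In particular, $\varphi \otimes \psi \in \CP_{AB}^*$ for every $\varphi \in \CP_A^*$.
\end{lemma}

\begin{proof}
By the bipolar theorem, $\CP_B^*$ is the closed convex cone generated by the forms $\psi(b) = f((b \otimes 1)y)$, where $y \in \C_{BR'}$, $f \in \C_{BR'}^*$ and $R'$ is any system. For such a form and $x \in \C_{AR}$, the vector $(T_\psi \otimes 1)x$ is obtained by applying $\Id \otimes f$ to $(T \otimes 1)(x \otimes y) \in \C_{(AR)(BR')}$. It lies in $\C_{AR}$ by the last inclusion in~\eqref{eq:theory}.
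\end{proof}

Let $\g_A$ be the Lie algebra of the closed group $\{U \st U, U^{-1} \in \CP_A\}$, so that $\kk_A = \{a \in \g_A \st u_A a = 0\}$. A \emph{null functional} of $A$ is a form $\psi \in \CP_A^*$ with $\psi(1)=0$.

\begin{lemma} \label{lemma:null}
\begin{enumerate}
\item[(a)] $\g_A$ is the common kernel of the null functionals of $A$. For each of them, $(a,b) \mapsto \psi(ab)$ is a positive semi-definite symmetric form on $\g_A$.
\item[(b)] $\g_A \otimes 1 + 1 \otimes \g_B \subset \g_{AB} \subset \g_A \otimes \g_B$.
\item[(c)] If $X \in \g_{AB}$ and $\psi$ is a null functional of $B$, then $(X^2)_\psi \in \CP_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $a \in \g_A$ and $\psi$ is null, then $t \mapsto \psi(e^{ta})$ is nonnegative and vanishes at $0$. So $\psi(a)=0$ and $\psi(a^2) \geq 0$. The form is symmetric because $\psi$ vanishes on $[\g_A,\g_A]$. Conversely, the null functionals form the dual cone of $\CP_A + \R 1$. If they all vanish at $a$, then $\R a$ lies in the closure of $\CP_A + \R 1$, and the exponential maps this closure into $\CP_A$.

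(b) The first inclusion is clear. Let $X \in \g_{AB}$. If $\varphi$ is a null functional of $A$ and $\psi \in \CP_B^*$, then $\varphi \otimes \psi$ is null, so $\varphi(X_\psi)=0$. Hence all slices $X_\psi$ lie in $\g_A$. The same holds on the other side.

(c) By (a) and (b) we have $X_\psi=0$. Therefore $(X^2)_\psi$ is the limit of $2t^{-2}(e^{tX})_\psi \in \CP_A$ as $t \to 0$.
\end{proof}

\subsection{Sectors}

\begin{lemma} \label{lemma:sectors}
\begin{enumerate}
\item[(a)] $\Z_A$ is the set of $a \in \g_A$ such that $\psi(a^2)=0$ for every null functional $\psi$.
\item[(b)] $\Z_A$ is a commutative algebra, spanned by completely positive minimal idempotents. It commutes with $\g_A$, and $\Z_A \cap \kk_A = \{0\}$.
\item[(c)] $\g_A \otimes \Z_B \subset \g_{AB}$ and $\Z_{AB} = \Z_A \otimes \Z_B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $1 \pm \e a \in \CP_A$ and let $\psi$ be null. Then $\psi(a)=0$, so $a \in \g_A$. Since $1-\e^2a^2 \in \CP_A$, we also get $\psi(a^2) \leq 0$, hence $\psi(a^2)=0$. Conversely, let $a \in \g_A$ satisfy $\psi(a^2)=0$ for all null $\psi$. The Cauchy--Schwarz inequality gives $\psi(ab)=0$ for $b \in \g_A$, so $a\g_A \subset \g_A$. All powers of $a$ then lie in $\g_A$, and so does $\log(1 \pm \e a)$ for small $\e$. Thus $a \in \Z_A$.

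(b) The set $\Z_A$ is a subspace containing $1$. It is an algebra, because
\[ 2(1 \pm \e^2 ab) = (1+\e a)(1 \pm \e b) + (1-\e a)(1 \mp \e b). \]
If $x$ spans an extreme ray of $\C_A$, the identity $2x = (1+\e a)x + (1-\e a)x$ shows that $x$ is an eigenvector of every $a \in \Z_A$. So $\Z_A$ is simultaneously diagonalisable over $\R$, and it is spanned by its minimal idempotents. An idempotent $z \in \Z_A$ is the limit of $e^{-t(1-z)} \in \CP_A$ as $t \to \infty$. For $a \in \g_A$, conjugation by $e^{ta}$ permutes the finitely many sectors, and fixes them by continuity. Finally, elements of $\kk_A$ have purely imaginary spectrum, whence $\Z_A \cap \kk_A = \{0\}$.

(c) For $a \in \g_A$ and a sector $z$ of $B$, we have $e^{ta \otimes z} = e^{ta} \otimes z + 1 \otimes (1-z) \in \CP_{AB}$. The algebra $\Z_{AB}$ contains $\Z_A \otimes 1$ and $1 \otimes \Z_B$. Conversely, let $X \in \Z_{AB}$. By Lemma~\ref{lemma:slice}, $X_\psi \in \Z_A$ whenever $\psi \in \CP_B^*$ and $\psi(1)>0$. These forms span $\End(V_B)^*$, and the same argument applies on the other side.
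\end{proof}

\subsection{Kraus algebras}

A \emph{Kraus algebra} of $A$ is a unital complex subalgebra $\M \subset \End(V_A^\Cx)$ which commutes with $\overline{\M}$ and satisfies $m\overline m \in \CP_A$ for all $m \in \M$.

\begin{lemma} \label{lemma:kraus}
\begin{enumerate}
\item[(a)] If $h$ commutes with $\overline h$ and $(h-c)\overline{(h-c)} \in \CP_A$ for every $c \in \Cx$, then $\Cx[h]$ is a Kraus algebra.
\item[(b)] A Kraus algebra $\M$ is contained in $\g_A^\Cx$, and its real elements lie in $\Z_A$.
\item[(c)] The map $m \mapsto u_Am$ is injective on $\M$. The set $\Q = \{ m \in \M \st u_Am \in u_A \overline{\M} \}$ is a $C^*$-algebra for the involution defined by $u_A m = u_A \overline{m^*}$. Its self-adjoint elements are the $m \in \M$ with $\im m \in \kk_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Factor a polynomial $f$ into linear factors. Then $f(h)\overline{f(h)}$ is a nonnegative multiple of a product of maps $(h-c)\overline{(h-c)}$.

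(b) For $m \in \M$ and $t \in \R$ we have $e^{2t \re m} = e^{tm}\overline{e^{tm}} \in \CP_A$. So $\re m \in \g_A$, and $\im m \in \g_A$ by considering $im$. If $m$ is real, then $m$ and $m^2$ lie in $\g_A$, and Lemma~\ref{lemma:sectors}(a) applies.

(c) Write $u = u_A$, fix $x$ in the interior of $\C_A$, and set $\langle m,n \rangle = u(m \overline n x)$. This Hermitian form is positive semi-definite. If $\langle m,m \rangle = 0$, then the positive map $m \overline m$ vanishes at an interior point, so it is zero. Then $(1+cm)\overline{(1+cm)} = 1 + 2\re(cm)$ lies in $\CP_A$ for every $c \in \Cx$, which forces $m=0$. So the form is definite, and $m \mapsto um$ is injective.

Conjugating the identity $um = u\overline{m^*}$ shows that $m^* \in \Q$ and $m^{**}=m$. For $m$, $n \in \Q$ we have
\[ umn = u\overline{m^*}n = un\overline{m^*} = u\overline{n^*m^*}, \]
so $\Q$ is a $*$-algebra. Moreover $\langle mn,n' \rangle = \langle n, m^*n' \rangle$, so left multiplication is a faithful $*$-representation of $\Q$ on a Hilbert space. The last assertion restates the condition $um = u\overline m$.
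\end{proof}

\subsection{A common imaginary unit}

Call $h \in \g_A^\Cx$ \emph{basic} if
\[ h \overline h = \overline h h, \qquad h^2 \in \g_A^\Cx, \qquad h \otimes h \in \g_{AA}^\Cx . \]

\begin{proposition} \label{prop:algebras}
One can attach to each system $A$ a Kraus algebra $\M_A$, containing $\Z_A$ and invariant under conjugation by $K_A$, so that $\M_{AB} = \M_A \otimes \M_B$ and every basic element of $\g_A^\Cx$ lies in $\M_A \cup \overline{\M_A}$.
\end{proposition}

\begin{proof}
If all basic elements of all systems $A$ lie in $\Z_A^\Cx$, take $\M_A = \Z_A^\Cx$. Otherwise, fix a system $R$ and a basic element $r \notin \Z_R^\Cx$. Since $r \overline r = (\re r)^2 + (\im r)^2$, Lemma~\ref{lemma:sectors}(a) gives a null functional $\psi$ of $R$ with $\psi(r \overline r)=1$. Note that $\psi(r^2) = \psi(\overline r^2) = 0$. Define
\[ \M_A = \{ m \in \End(V_A^\Cx) \st m \otimes r \in \g_{AR}^\Cx \}. \]
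This is a subspace of $\g_A^\Cx$. It contains $\Z_A$, is invariant under conjugation by $K_A$, and satisfies $[\g_A^\Cx, \M_A] \subset \M_A$. Also $r \in \M_R$, and $\M_{AB}$ contains $\M_A \otimes 1$ and $1 \otimes \M_B$.

Let $m$, $n \in \M_A$. The commutator
\[ [m \otimes r, \overline n \otimes \overline r] = [m,\overline n] \otimes r \overline r \]
lies in $\g_{AR}^\Cx \subset \g_A^\Cx \otimes \g_R^\Cx$, so its slice by $\psi$ vanishes. Hence $[m,\overline n]=0$. For $X = m \otimes r + \overline m \otimes \overline r \in \g_{AR}$ we then have $(X^2)_\psi = 2m\overline m$, so $m \overline m \in \CP_A$. This applies equally to $m-c$ for $c \in \Cx$. By Lemma~\ref{lemma:kraus}, every power of $m$ lies in $\g_A^\Cx$.

We use this for the system $AR$ and the element $m \otimes 1 + s(1 \otimes r) \in \M_{AR}$, where $s \in \R$. Its cube lies in $\g_{AR}^\Cx$ for every $s$. The coefficient of $s$ is $3m^2 \otimes r$, so $m^2 \in \M_A$. A subspace which is stable under squares and commutators is an algebra. Hence $\M_A$ is a Kraus algebra.

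It follows that $\M_A \otimes \M_B \subset \M_{AB}$. Conversely, if $Y \in \M_{AB}$, then $Y \otimes r \in \g_{AR}^\Cx \otimes \g_B^\Cx$ by Lemma~\ref{lemma:null}(b). So all slices of $Y$ lie in $\M_A$, and likewise in $\M_B$ on the other side. This proves that $\M_{AB} = \M_A \otimes \M_B$.

Finally, let $h \in \g_A^\Cx$ be basic and let $\varphi$ be a null functional of $AR$. Since $r \otimes 1 + 1 \otimes r \in \M_{RR}$, the map
\[ D = r\overline r \otimes 1 + 1 \otimes r \overline r + r \otimes \overline r + \overline r \otimes r \]
lies in $\CP_{RR}$. Define $\theta \in \CP_{AA}^*$ by $\theta(T) = (\varphi \otimes \varphi)(T \otimes D)$, where the first copy of $\varphi$ acts on the first copies of $A$ and $R$, and the second on the second. The form $\varphi$ vanishes at $1 \otimes 1$, $1 \otimes r$ and $h \otimes 1$. Expanding $D$, we find
\[ \theta(1) = 0, \qquad \theta(h \otimes h) = 2 \varphi(h \otimes r) \, \varphi(h \otimes \overline r). \]
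So $\theta$ is null, and it must vanish at $h \otimes h \in \g_{AA}^\Cx$. The product $\varphi(h \otimes r)\varphi(h \otimes \overline r)$ thus vanishes on the convex cone of all null functionals $\varphi$. Hence one of the two factors vanishes identically on that cone. By Lemma~\ref{lemma:null}(a), either $h \otimes r$ or $h \otimes \overline r$ lies in $\g_{AR}^\Cx$. That is, $h \in \M_A$ or $\overline h \in \M_A$.
\end{proof}

We fix such a family $(\M_A)$ and let $\Q_A \subset \M_A$ be the $C^*$-algebra of Lemma~\ref{lemma:kraus}(c). We write $\Q_A^{\mathrm{sa}}$ for its self-adjoint part.

\subsection{Interactions of rank two}

\begin{proposition} \label{prop:rank-two}
Let $a \in \kk_A$ and $b \in \g_A$ commute, and let $a' \in \kk_B \setminus \{0\}$ and $b' \in \g_B$. Assume that
\[ X = b \otimes a' + a \otimes b' \in \g_{AB}. \]
Then there is $h \in \Q_A^{\mathrm{sa}}$ with $\re h \in b + \R a$ and $\im h \in \R a$.
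\end{proposition}

\begin{proof}
Since $a' \notin \Z_B$, there is a null functional $\psi$ of $B$ with $\psi(a'^2)=1$. Put
\[ s = \psi(a'b'), \qquad c' = b'-sa', \qquad \rho = \psi(c'^2)^{1/2}, \qquad h = b + sa + i\rho a. \]
Then $\psi(a'c') = \psi(c'a') = 0$, and $h$ commutes with $\overline h$. For real $\alpha$ and $\beta$, the operator
\[ Y = (b+sa-\alpha) \otimes a' + (a-\beta) \otimes c' \]
differs from $X$ by an element of $1 \otimes \g_B$, so it lies in $\g_{AB}$. By Lemma~\ref{lemma:null}(c),
\[ (Y^2)_\psi = (b+sa-\alpha)^2 + \rho^2(a-\beta)^2 = (h-c)\overline{(h-c)} \in \CP_A, \qquad \textnormal{where } c = \alpha + i\rho\beta. \]
If $\rho>0$, this covers every $c \in \Cx$. If $\rho=0$, then $h$ is real, and we obtain every $c$ by adding the nonnegative scalar $(\im c)^2$. By Lemma~\ref{lemma:kraus}, $\Cx[h]$ is a Kraus algebra, and $h$, $h^2 \in \g_A^\Cx$.

Now couple two copies of $A$ to one copy of $B$. The sum of the two copies of $X$ is
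\[ (b \otimes 1 + 1 \otimes b) \otimes a' + (a \otimes 1 + 1 \otimes a) \otimes b' \in \g_{AAB}. \]
The same argument, with the same $\psi$, gives $(h \otimes 1 + 1 \otimes h)^2 \in \g_{AA}^\Cx$. Hence $h \otimes h \in \g_{AA}^\Cx$, and $h$ is basic. Replacing $h$ by $\overline h$ if necessary, we have $h \in \M_A$. Since $\im h \in \kk_A$, we conclude that $h \in \Q_A^{\mathrm{sa}}$.
\end{proof}

\subsection{Compressions} \label{section:compressions}

Every theory can be enlarged as follows. The new systems are the pairs $(A,\pi)$, where $\pi \in \CP_A$ is an idempotent with $u_A\pi = u_A$. The cone of $(A,\pi)$ is $\pi \C_A = \C_A \cap \pi V_A$, and its unit is the restriction of $u_A$. The product is $(A,\pi)(B,\pi') = (AB,\pi \otimes \pi')$.

A positive form $f$ on $\pi\C_A$ extends to the positive form $f\pi$ on $\C_A$, so~\eqref{eq:theory} holds. The system $(A,1)$ has the same completely positive maps as $A$, and we identify the two. If an element of $\CP_A$, $\g_A$ or $\kk_A$ commutes with $\pi$, then its restriction to $\pi V_A$ is an element of the corresponding set for $(A,\pi)$.

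\section{Proof of Theorem~\ref{theorem:hamiltonian}} \label{section:hamiltonian}

We enlarge the theory as in Section~\ref{section:compressions} and apply Proposition~\ref{prop:algebras} to the enlarged theory. Parts (a) and (b) follow from that proposition and Lemma~\ref{lemma:kraus}. For (c), note that intersections of subspaces commute with tensor products:
\[ u_{AB}\M_{AB} \cap u_{AB}\overline{\M_{AB}} = \big(u_A\M_A \cap u_A \overline{\M_A}\big) \otimes \big(u_B\M_B \cap u_B \overline{\M_B}\big). \]
Hence $\Q_{AB} = \Q_A \otimes \Q_B$, and the involution is the product involution.

We turn to (d). Fix systems $A$, $B$ of the original theory, and set
\[ \uu_A = \{ \im h \st h \in \Q_A^{\mathrm{sa}} \} \subset \kk_A, \qquad \mathfrak{d} = \kk_A \otimes \Z_B + \Z_A \otimes \kk_B \subset \kk_{AB}. \]
The main point is to prove that
\begin{equation} \label{eq:goal}
\kk_{AB} = \uu_{AB} + \mathfrak{d}.
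\end{equation}

Let $\pp_A = \g_A/(\kk_A + \Z_A)$, and denote by $[a]$ the class of $a \in \g_A$. Since $\kk_A$ is the kernel of $a \mapsto u_Aa$ on $\g_A$, Lemma~\ref{lemma:null}(b) gives
\[ \kk_{AB} \subset \kk_A \otimes \g_B + \g_A \otimes \kk_B. \]
Passing to the quotient in one factor, we obtain two linear maps
\[ \mu : \kk_{AB} \to \kk_A \otimes \pp_B, \qquad \nu : \kk_{AB} \to \pp_A \otimes \kk_B, \]
which are equivariant under $K_A \times K_B$. They describe the action of $B$ on $A$ and the reaction. The \emph{left support} of a tensor in $E \otimes F$ is the smallest subspace $E' \subset E$ such that the tensor lies in $E' \otimes F$.

\begin{claim} \label{claim:reaction}
The maps $\mu$ and $\nu$ both have kernel $\mathfrak{d}$.
\end{claim}

\begin{proof}
Both vanish on $\mathfrak{d}$. Suppose that $\nu(X)=0$, and write $X = X_1+X_2$ with $X_1 \in \kk_A \otimes \g_B$ and $X_2 \in \Z_A \otimes \g_B$. By Lemma~\ref{lemma:sectors}(c), $X_2$ lies in $\g_{AB}$, and so does $X_1$. Write $X_1 = \sum a_i \otimes b_i$ with linearly independent $a_i \in \kk_A$.

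For every null functional $\psi$ of $B$, the map $\sum_{i,j} \psi(b_ib_j) a_ia_j$ is completely positive and is annihilated by $u_A$. It is therefore zero. Take its trace. The matrix $(\tr (a_ia_j))$ is negative definite because $K_A$ is compact, and the matrix $(\psi(b_ib_j))$ is positive semi-definite. Hence $\psi(b_i^2)=0$ for all $i$, and $X_1 \in \kk_A \otimes \Z_B$.

Now $u_{AB}X_2=0$, and $z \mapsto u_Az$ is injective on $\Z_A$. So $X_2 \in \Z_A \otimes \kk_B$, and $X \in \mathfrak{d}$. The argument for $\mu$ is symmetric.
\end{proof}

\begin{claim} \label{claim:tori}
Let $\mathfrak{w} \subset \kk_{AB}$ be a subspace which is invariant under $K_A \times K_B$ and not contained in $\mathfrak{d}$. Then there are maximal tori $T_A \subset K_A$, $T_B \subset K_B$, and an element of $\mathfrak{w} \setminus \mathfrak{d}$ which commutes with $T_A \times T_B$.
\end{claim}

\begin{proof}
Take $X \in \mathfrak{w} \setminus \mathfrak{d}$ and a nonzero $k$ in the left support of $\mu(X)$. Choose a maximal torus $T_A$ whose Lie algebra contains $k$, and let $X'$ be the average of $X$ under conjugation by $T_A$. This averaging fixes $k$, so $\mu(X') \neq 0$. By Claim~\ref{claim:reaction}, $\nu(X') \neq 0$. In the same way we find $T_B$ such that the average $X''$ of $X'$ over $T_B$ satisfies $\nu(X'') \neq 0$. The element $X''$ still commutes with $T_A$.
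\end{proof}

\begin{claim} \label{claim:core}
Let $X \in \kk_{AB}$ commute with a product $T_A \times T_B$ of maximal tori, and let $\mathfrak{s}$ be the left support of $\mu(X)$. Then every element of the left support of $\nu(X)$ has the form $[\re h]$, for some $h \in \Q_A^{\mathrm{sa}}$ with $\im h \in \mathfrak{s}$.
\end{claim}

\begin{proof}
Let $\tor_A$ be the Lie algebra of $T_A$ and $\mathfrak{c}_A$ its centraliser in $\g_A$, and use the same notation for $B$. We have $X \in \mathfrak{c}_A \otimes \mathfrak{c}_B$ and $\mathfrak{c}_A \cap \kk_A = \tor_A$. Since $u_{AB}X=0$, it follows that $X \in \tor_A \otimes \mathfrak{c}_B + \mathfrak{c}_A \otimes \tor_B$. After subtracting an element of $\tor_A \otimes \Z_B$, we may write
\[ X = \sum_j b_j \otimes t_j' + \sum_i t_i \otimes b_i' . \]
Here $b_j \in \mathfrak{c}_A$, $t_i \in \tor_A$, the $t_j'$ form a basis of $\tor_B$, and the $b_i'$ form a basis of a complement of $\tor_B \oplus \Z_B$ in $\mathfrak{c}_B$. Then $\mathfrak{s}$ is spanned by the $t_i$, and the left support of $\nu(X)$ is spanned by the $[b_j]$.

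A \emph{weight} of $T_A$ is a nonzero $\kappa \in \tor_A^*$ such that every $t \in \tor_A$ acts by the scalar $i\kappa(t)$ on some common nonzero vector of $V_A^\Cx$. The weights span $\tor_A^*$, because the action is faithful. The kernel of a weight $\kappa$ is the Lie algebra of a subtorus. The average of this subtorus is a completely positive idempotent which preserves $u_A$ and commutes with $\mathfrak{c}_A$. Let $A_\kappa$ be the corresponding compression. On $A_\kappa$, each $t \in \tor_A$ restricts to $\kappa(t)a_\kappa$, for a fixed nonzero $a_\kappa \in \kk_{A_\kappa}$.

Fix a weight $\kappa'$ of $T_B$. Write $B' = B_{\kappa'}$, $a' = a_{\kappa'}$ and $b = \sum_j \kappa'(t_j') b_j$. As $\kappa'$ varies, the classes $[b]$ span the left support of $\nu(X)$. It thus suffices to find $h$ for $[b]$. We denote operators and their restrictions by the same letters. Restricting $X$ to $AB'$ gives
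\begin{equation} \label{eq:restricted}
b \otimes a' + \sum_i t_i \otimes b_i' \in \g_{AB'} .
\end{equation}

For each weight $\kappa$ of $T_A$, restrict further to $A_\kappa B'$. We obtain $b \otimes a' + a_\kappa \otimes b'_\kappa$, where $b'_\kappa = \sum_i \kappa(t_i)b_i'$ commutes with $a'$. We apply Proposition~\ref{prop:rank-two} with the roles of the two systems exchanged. It shows that $b'_\kappa \in \R a' + \re \mathcal{H}$, where
\[ \mathcal{H} = \{ h' \in \Q_{B'}^{\mathrm{sa}} \st \im h' \in \R a' \}. \]
The real elements of $\mathcal{H}$ lie in $\Z_{B'}$ and form a subspace of codimension at most one in $\mathcal{H}$. So there is a single $c \in \g_{B'}$ such that $b'_\kappa \in \R a' + \R c + \Z_{B'}$ for every weight $\kappa$. Since the weights span $\tor_A^*$, we deduce that on $AB'$
\[ \sum_i t_i \otimes b_i' \in t_0 \otimes a' + t \otimes c + \mathfrak{s} \otimes \Z_{B'} \]
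for some $t_0$, $t \in \mathfrak{s}$. By~\eqref{eq:restricted} and Lemma~\ref{lemma:sectors}(c),
\[ (b+t_0) \otimes a' + t \otimes c \in \g_{AB'}. \]
The operators $t$ and $b+t_0$ commute. Proposition~\ref{prop:rank-two} now gives $h \in \Q_A^{\mathrm{sa}}$ with $\re h \in b+t_0+\R t$ and $\im h \in \R t$. Then $[\re h] = [b]$ and $\im h \in \mathfrak{s}$.
\end{proof}

We can now prove~\eqref{eq:goal}. Let $\mathfrak{h}_B = \{ [\re h'] \st h' \in \Q_B^{\mathrm{sa}} \}$. Choose decompositions
\[ \kk_A = \uu_A \oplus \uu_A^\perp, \qquad \pp_B = \mathfrak{h}_B \oplus \mathfrak{h}_B^\perp, \]
invariant under the compact groups $K_A$ and $K_B$ respectively. Let $\mathfrak{w}$ be the set of $X \in \kk_{AB}$ such that $\mu(X)$ has zero component in $\uu_A \otimes \mathfrak{h}_B$. The identity
\[ \im(h \otimes h') = \im h \otimes \re h' + \re h \otimes \im h' \]
shows that $\mu(\uu_{AB}) = \uu_A \otimes \mathfrak{h}_B$. Hence $\kk_{AB} = \uu_{AB} + \mathfrak{w}$, and it remains to see that $\mathfrak{w} \subset \mathfrak{d}$.

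If this fails, Claim~\ref{claim:tori} gives $X \in \mathfrak{w} \setminus \mathfrak{d}$ commuting with a product of maximal tori. By Claim~\ref{claim:core} with $A$ and $B$ exchanged, $\mu(X) \in \kk_A \otimes \mathfrak{h}_B$. As $X \in \mathfrak{w}$, the left support of $\mu(X)$ lies in $\uu_A^\perp$. We have $\nu(X) \neq 0$ by Claim~\ref{claim:reaction}. So Claim~\ref{claim:core} gives $h \in \Q_A^{\mathrm{sa}}$ with $[\re h] \neq 0$ and $\im h \in \uu_A^\perp \cap \uu_A = \{0\}$. But then $h$ is real, so $h \in \Z_A$ and $[\re h]=0$. This contradiction proves~\eqref{eq:goal}.

The description of $\kk_S$ in (d) follows by induction on $n$, using $\Z_{AB} = \Z_A \otimes \Z_B$ and $\uu_A \otimes \Z_B \subset \uu_{AB}$. The exponential of $-i(H - \overline H) = 2\im H$ is $w\overline w$ with $w = e^{-iH}$, and the exponential of $X_0$ is controlled. By (a) and (b), the maps $w \overline w$ with $w \in \Q_S$ unitary form a normal subgroup of $K_S$. So the products $w\overline w\,U_0$ form a group. This group contains the one-parameter subgroups generated by a spanning set of $\kk_S$, hence it contains $K_S^0$. \qed

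\section{Proofs of the corollaries} \label{section:corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:bell}]
Controlled maps are sums of products of local completely positive maps. By Theorem~\ref{theorem:hamiltonian}, an attainable state is therefore a finite sum of vectors
\begin{equation} \label{eq:attainable}
T^{(k)} w_k \overline{w_k} \cdots T^{(1)} w_1 \overline{w_1} (x_1 \otimes \cdots \otimes x_n),
\end{equation}
with $w_j \in \Q_S$, $x_l \in \C_{A_l}$ and $T^{(j)} = T_1^{(j)} \otimes \cdots \otimes T_n^{(j)}$, $T_l^{(j)} \in \CP_{A_l}$. Taking direct sums of Hilbert spaces, it suffices to represent one such vector, with an unnormalised $\rho$.

If all projections in all the algebras $\Q_R$ are real, then $\Q_S = \Z_S^\Cx$ and each $w_j\overline{w_j}$ is a nonnegative combination of product sectors. The vector~\eqref{eq:attainable} is then a sum of product vectors, and we are done. So we may fix a system $R$ with a non-real projection $q \in \Q_R$. By Lemma~\ref{lemma:sectors}(a), there is a null functional $\psi_0$ of $R$ with $\psi_0(q\overline q)=1$.

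Define a sesquilinear map $L_l$ on $E_l = \Q_{A_l}^{\otimes k}$, with values in $V_{A_l}^\Cx$, by
\[ L_l(m_1 \otimes \cdots \otimes m_k,\ n_1 \otimes \cdots \otimes n_k) = T_l^{(k)} m_k \overline{n_k} \cdots T_l^{(1)} m_1 \overline{n_1}\, x_l . \]
The vector~\eqref{eq:attainable} equals $(L_1 \otimes \cdots \otimes L_n)(w,w)$, where $w = w_1 \otimes \cdots \otimes w_k$ is regarded as an element of $E_1 \otimes \cdots \otimes E_n$.

We claim that $L_l(\xi,\xi) \in \C_{A_l}$ for every $\xi \in E_l$. Write $\xi = \sum_\alpha m_1^\alpha \otimes \cdots \otimes m_k^\alpha$, with $\alpha$ ranging over $\{0,1\}^N$ for some $N$. Set $e_0 = 1-q$, $e_1 = q$, $e_\alpha = e_{\alpha_1} \otimes \cdots \otimes e_{\alpha_N}$ and $\e_\alpha = (-1)^{\alpha_1 + \dots + \alpha_N}$. The operators $e_\alpha \overline{e_\beta}$ are mutually orthogonal idempotents. The form $\psi = \psi_0^{\otimes N} \in \CP_{R^N}^*$ satisfies $\psi(e_\alpha \overline{e_\beta}) = \e_\alpha \e_\beta$. Consider the elements
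\[ W_1 = \sum_\alpha \e_\alpha m_1^\alpha \otimes e_\alpha, \qquad W_j = \sum_\alpha m_j^\alpha \otimes e_\alpha \quad (2 \leq j \leq k) \]
of $\Q_{A_lR^N}$. The map
\[ T = (T_l^{(k)} \otimes 1) W_k \overline{W_k} \cdots (T_l^{(1)} \otimes 1) W_1 \overline{W_1} \]
is completely positive, and $L_l(\xi,\xi) = T_\psi x_l$. The claim follows from Lemma~\ref{lemma:slice}.

Let $H_l$ be the Hilbert space obtained from $E_l$ and the positive semi-definite form $u_{A_l}L_l$ by factoring out its kernel. For $f \in \C_{A_l}^*$, the form $fL_l$ is positive semi-definite and dominated by a multiple of $u_{A_l}L_l$. Hence $L_l$ descends to $H_l$. The formula $\Lambda_l(|\xi\rangle\langle\eta|) = L_l(\xi,\eta)$ defines a linear map which sends positive operators into $\C_{A_l}$ and satisfies $u_{A_l}\Lambda_l = \tr$. We take $\rho = |w\rangle\langle w|$.

Composing a measurement of $A_l$ with $\Lambda_l$ gives a quantum measurement on $H_l$, so the correlations of $\omega$ are quantum. Conversely, in quantum mechanics every state is attainable.
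\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:circuit}]
The sectors commute with all gates. Splitting the input along sectors, we may assume that each gate acts as $w_j\overline{w_j}$ composed with a product of local reversible maps. Here $w_j$ is a unitary supported on the wires of that gate. By Theorem~\ref{theorem:hamiltonian}(b), the local maps can be moved to the input, at the cost of replacing each $w_j$ by another unitary on the same wires. The final state is then $w\overline w(x_1 \otimes \cdots \otimes x_n)$, where $w$ is the product of these unitaries.

We use the construction of the previous proof with $k=1$ and $T^{(1)}=1$. The positivity of $L_l(m,m) = m\overline m x_l$ is now immediate. The space $H_l$ is a quotient of $\Q_{A_l}$, on which left multiplication is a $*$-representation. The vector $w \in H_1 \otimes \cdots \otimes H_n$ is the result of applying the unitaries, in order, to the product unit vector $1 \otimes \cdots \otimes 1$.
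\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
We use Theorem~\ref{theorem:main}. Let $\C$ have a complex Peirce decomposition. The projections onto $V_0$ and $V_1$ are limits of positive multiples of the maps~\eqref{eq:peirce}, so they preserve $\C$. By~\eqref{eq:coherent}, $\C \cap V_0$ and $\C \cap V_1$ are nonzero proper faces, which span $V_0$ and $V_1$. The maps~\eqref{eq:peirce} with $|\lambda|=1$ form a nontrivial circle of automorphisms which fixes both faces pointwise. Averaging over this circle shows that the sum of the two faces meets the interior of $\C$.

A connected compact group of automorphisms of a polyhedral cone fixes every extreme ray pointwise, so it is trivial. For real positive semi-definite matrices, the circle acts by $x \mapsto g_t x g_t^{\mathsf{T}}$, with $g_t$ continuous and $g_0=1$. The two faces consist of the matrices supported on two subspaces whose sum is the whole space. We have $g_t \xi = \pm \xi$ for $\xi$ in either subspace, so $g_t=1$ by continuity. Thus neither kind of cone has a complex Peirce decomposition.

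The cone over the $d$-dimensional ball is isomorphic to
\[ \{ (r,z,s) \in \R_+ \times \R^{d-1} \times \R_+ \st |z|^2 \leq rs \}. \]
Its nonzero proper faces are rays. A complex Peirce decomposition must therefore have $\dim V_{1/2} = d-1$, which has to be even and positive. In that case, an orthogonal complex structure on $\R^{d-1}$ provides one.
\end{proof}

\end{document}
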